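\documentclass[11pt, letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\pop}{pop}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\tot}{tot}

\title{Hardness of Approximate Diameter from the Orthogonal Vectors Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One breadth-first search approximates the diameter of an undirected graph within a factor of 2. Dalirrooyfard, Li and Vassilevska Williams [FOCS'21] showed that a $(2-\frac1k-\eps)$-approximation needs $m^{1+1/(k-1)-o(1)}$ time under the Strong Exponential Time Hypothesis (SETH). SETH has since been announced to be false. Their reduction remains meaningful under the $k$-Orthogonal Vectors hypothesis, but to reach the factor 2 it needs that hypothesis for arbitrarily large $k$.

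We show that the weakest member of this family, the Orthogonal Vectors (OV) conjecture for \emph{two} lists, already rules out a $(2-\eps)$-approximation in near-linear time. Under OV we obtain the same exponents as before for $k=3$ and $k=4$, and the exponent $1+17^{-k}$ for every $k$. We also strengthen the entire earlier tradeoff: under the $k$-OV hypothesis it holds, with no loss in ratio or exponent, on graphs of maximum degree 3 and against algorithms with additive error $m^{o(1)}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The \emph{diameter} of a graph is the greatest distance between two of its vertices. In an unweighted graph with $m$ edges, a search from every vertex finds it in $O(m^2)$ time, and nothing polynomially faster is known for sparse graphs. A search from a single vertex takes $O(m)$ time and gives a 2-approximation.

Several algorithms lie between these extremes. Building on Aingworth, Chekuri, Indyk and Motwani \cite{ACIM99}, the papers \cite{RV13,CLRSTV14} reach ratio $3/2$ in $\tilde O(m^{3/2})$ time. For undirected graphs, Cairo, Grossi and Rizzi \cite{CGR16} reach ratio $2-2^{-k}$, up to an additive error, in $\tilde O(m^{1+1/(k+1)})$ time. Kirkpatrick, Roditty, Qi and Vassilevska Williams \cite{KRQV26} recently derandomized that scheme.

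On the other side, Dalirrooyfard, Li and Vassilevska Williams \cite{DLV21} proved that under SETH a $(2-\frac1k-\eps)$-approximation in unweighted, undirected graphs needs $m^{1+1/(k-1)-o(1)}$ time. Earlier work had settled $k=2$ \cite{RV13}, $k=3$ \cite{BRSVW18,Li21} and $k=4$ \cite{Bon21}, as well as all $k$ in directed graphs \cite{Li21,DW21}. This curve is still the best known (see \cite{KRQV26}). The nondeterministic algorithms of Li \cite{Li21} are a barrier to raising it by deterministic reductions.

The hypothesis behind the curve is now in doubt. In October 2026, OpenAI and Anthropic independently announced subexponential algorithms for satisfiability that refute SETH (see \cite{OAI26} and the accounts in \cite{Chu26,Fis26}). What remains of \cite{DLV21} is a reduction from the $k$-Orthogonal Vectors problem ($k$-OV), whose hardness used to be derived from SETH \cite{Wil05}. The $k$-OV hypotheses are still open \cite{Chu26}. Each of them implies the case $k=2$, called the \emph{OV conjecture}, and no converse is known.

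It matters which of them one needs. Suppose that 3-OV on lists of length $N$ could be solved in time $N^{3-\delta}\poly(d)$. Grouping the lists in three would solve $k$-OV in time $N^{k-\delta k/3+O(1)}\poly(d)$. For large $k$ this is less than the size $N^{k-1}$ of the graph built in \cite{DLV21}, so that reduction would no longer give any superlinear bound. The OV conjecture could still be true in this situation. We know of no earlier lower bound for undirected Diameter beyond ratio $3/2$ that rests on OV alone.

The obstacle is that the earlier reductions use the $k$ lists in an essential way. A vertex stores up to $k-1$ input vectors and a path exchanges them one at a time, so each vector can be inspected separately. With only two lists, a vertex has to store \emph{pieces of the index} of a vector. It learns nothing about the vector until it has all the pieces. Our main result overcomes this.

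\begin{theorem}
\label{thm:main}
Assume the OV conjecture. Let $k\ge2$ be an integer and let $\eps>0$. A $(2-\frac1k-\eps)$-approximation of Diameter in unweighted, undirected graphs with $m$ edges requires
\begin{enumerate}
\item[(a)] $m^{1+1/(k-1)-o(1)}$ time if $k=3$ or $k=4$, and
\item[(b)] $m^{1+17^{-k}-o(1)}$ time for every $k$. This bound holds even on graphs of maximum degree 3, and even if an additive error of $m^{o(1)}$ is allowed.
\end{enumerate}
\end{theorem}

\begin{corollary}
Under the OV conjecture, no $m^{1+o(1)}$-time algorithm approximates the diameter of unweighted, undirected graphs within a constant factor smaller than 2. Moreover, a $3/2$-approximation requires $m^{3/2-o(1)}$ time.
\end{corollary}

So the optimality of the single search, which is the main consequence of \cite{DLV21}, follows from OV alone. So does the optimality of the running time of \cite{RV13,CLRSTV14}. For $k\ge5$ our exponent under OV is smaller than $1+1/(k-1)$, and we do not know whether OV implies the full curve.

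Our second result keeps the full curve and strengthens its conclusion. The hard instances of \cite{DLV21} have diameter $k$ or at least $2k-1$, so they do not constrain an algorithm with a sufficiently large constant additive error. Subdividing their edges does not restore the ratio, because the midpoints of edges leave only a guaranteed gap of $k+1$ versus $2k-1$. We remove this loss.

\begin{theorem}
\label{thm:robust}
Let $k\ge2$ and $\eps>0$, and assume the $k$-OV hypothesis. A $(2-\frac1k-\eps)$-approximation of Diameter in unweighted, undirected graphs with $m$ edges requires $m^{1+1/(k-1)-o(1)}$ time, even on graphs of maximum degree 3 and even if an additive error of $m^{o(1)}$ is allowed.
\end{theorem}

Theorem~\ref{thm:robust} implies the main theorem of \cite{DLV21}. For $k=2$, hardness in graphs of constant degree is due to Dahlgaard and Evald \cite{DE16}.

We borrow several ideas. Storing labels in stacks, taking vertices to be collections of stacks, and certifying them with coordinate arrays all come from \cite{DLV21} and its predecessors \cite{BRSVW18,Li21,DW21}. Our graphs for $k=3$ and $k=4$ are modeled on those of \cite{Li21} and \cite{Bon21,DLV21}. Reducing degrees with binary trees and long paths is a standard device, used for Diameter in \cite{DE16}.

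\paragraph{Outline.}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:small} proves Theorem~\ref{thm:main}(a). Section~\ref{sec:overview} explains the ideas behind the general reduction, and Section~\ref{sec:general} carries it out, proving Theorem~\ref{thm:main}(b). Section~\ref{sec:robust} proves Theorem~\ref{thm:robust}.

\section{Preliminaries}
\label{sec:prelim}

We write $[a]=\{1,\dots,a\}$. The two \emph{sides} are $L$ and $R$, and $\bar s$ is the side opposite to $s$. Unions of multisets keep multiplicities.

\paragraph{$k$-OV.}
An instance consists of lists $A_1,\dots,A_k$, each of $N$ vectors from $\{0,1\}^d$. A \emph{solution} is a choice of one vector from each list such that no coordinate is 1 in all $k$ of them. We speak of the \emph{Yes case} if a solution exists and of the \emph{No case} otherwise. The \emph{$k$-OV hypothesis} says that for no $\delta>0$ can a bounded-error randomized algorithm decide this in time $O(N^{k-\delta}\poly(d))$. This is the moderate-dimension form, which is implied by the form with $d=O(\log N)$. OV means 2-OV.

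We assume that no input vector is zero, since otherwise the answer is Yes. We pad lists by repeating vectors when convenient.

\paragraph{Stacks.}
Suppose that each of the \emph{positions} $1,\dots,K$ has a finite set of \emph{labels}. A \emph{left stack} of length $h$ is a sequence of labels for positions $1,2,\dots,h$. A \emph{right stack} of length $h$ is a sequence of labels for positions $K,K-1,\dots,K-h+1$. The first label is the \emph{bottom} and the last is the \emph{top}. We write $|S|$ for the length of $S$, and $S+y$ for $S$ with the label $y$ placed on top.

In the Yes case we fix an assignment $x^*$ of labels to all positions that describes a solution. Then $\agr(S)$ denotes the length of the longest prefix of $S$ that agrees with $x^*$.

\paragraph{Coordinate arrays.}
These are a variant of the arrays of \cite{DLV21}, and are used only in Section~\ref{sec:robust}. There $K=k$, and the labels of position $i$ are the vectors of $A_i$.

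\begin{definition}
A \emph{coordinate array} is a tuple $c\in[d]^{k-1}$. A left stack \emph{satisfies} $c$ if, for each position $i$ that it holds, its vector there is 1 at $c_j$ for all $j\ge i$. A right stack \emph{satisfies} $c$ if the same holds for all $j<i$.
\end{definition}

If a stack satisfies $c$, so does each of its prefixes.

\begin{lemma}
\label{lem:array}
In the No case, every left stack and every right stack satisfy a common array. In the Yes case, if a left stack $S$ and a right stack $T$ of length at most $k-1$ agree entirely with $x^*$ and satisfy a common array, then $|S|+|T|\le k-1$.
\end{lemma}
\begin{proof}
For each $j$, take the vectors of the left stack at positions up to $j$ and those of the right stack at positions above $j$. They come from distinct lists, so in the No case they share a 1 in some coordinate, which we call $c_j$.

For the second statement, suppose that $|S|+|T|\ge k$ and put $j=|S|\in[k-1]$. Then $S$ holds positions $1,\dots,j$ and $T$ holds positions $j+1,\dots,k$. All vectors of $x^*$ are therefore 1 at $c_j$, a contradiction.
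\end{proof}

\paragraph{From gaps to lower bounds.}
An \emph{$\alpha$-approximation with additive error $\beta$} outputs a value between $D/\alpha-\beta$ and $D$, where $D$ is the diameter. If no error is mentioned, then $\beta=0$. ``Requires $m^{1+\theta-o(1)}$ time'' means that there is no $O(m^{1+\theta-\delta})$-time algorithm for any $\delta>0$. In proofs we may take $\delta<\theta$.

\begin{lemma}
\label{lem:transfer}
Fix constants $D_0<D_1$, $\alpha<D_1/D_0$ and $0<\delta<\theta\le1$. Suppose that on graphs of maximum degree 3 there is an $\alpha$-approximation with additive error $m^{o(1)}$ that runs in time $O(m^{1+\theta-\delta})$. Then, for a connected graph $G$ with at most $M$ edges, the following cases can be distinguished in time $O(M^{1+\theta-\delta/2})$:
\begin{enumerate}
\item[(i)] $G$ has a vertex cover whose vertices are at pairwise distance at most $D_0-2$;
\item[(ii)] $G$ has diameter at least $D_1$.
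\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda=\lceil M^{\delta/4}\rceil$. Replace each vertex $v$ by a balanced binary tree with one leaf per edge at $v$. Replace each edge by a path of length $\lambda$ between the two corresponding leaves. The new graph $G'$ has maximum degree 3 and $O(\lambda M)$ edges.

Each edge of $G$ gives a path of length at most $\lambda'=\lambda+2\lceil\log_2M\rceil$ between two roots, and these paths cover all vertices of $G'$. In case (i), every vertex of $G'$ is thus within $\lambda'$ of the root of a cover vertex. So $G'$ has diameter at most $\lambda'D_0=(1+o(1))\lambda D_0$. In case (ii) its diameter is at least $\lambda D_1$.

The additive error is $o(\lambda)$, so the approximation separates the two cases once $M$ exceeds a constant. The running time is as claimed because $(1+\delta/4)(1+\theta-\delta)\le1+\theta-\delta/2$.
\end{proof}

\section{Main theorem for $k=3$ and $k=4$}
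\label{sec:small}

Take an OV instance with lists of length $N$, and let $q=\lceil\sqrt N\rceil$. We pad both lists to length $q^2$.

\subsection{Three versus five}

Split the second list into $q$ groups of $q$ vectors, and treat each group $\{b_y:y\in[q]\}$ separately. A \emph{head} is an element of $\{L,R\}\times[q]$. Index the first list by pairs of heads $h,h'$ on opposite sides, writing $a_{hh'}=a_{h'h}$. A \emph{tag} is either $\bot$ or a pair $(i,j)\in[d]^2$.

\paragraph{Construction of the graph.}
For each head $h$ there are vertices $(h,y)$ for $y\in[q]$ and vertices $[h,\tau]$ for tags $\tau$. The edges are as follows.
\begin{itemize}
\item $(h,y)$ is joined to $[h,\bot]$, and to $[h,(i,j)]$ if $b_y[i]=1$ or $b_y[j]=1$.
\item $[h,\tau]$ is joined to $[h,\tau']$ for all $\tau'\ne\tau$.
\item (Cross edges.) For distinct $h,h'$ on the same side, $[h,\bot]$ is joined to $[h',\bot]$. For $h,h'$ on opposite sides, $[h,(i,j)]$ is joined to $[h',(i,j)]$ if $a_{hh'}[i]=a_{hh'}[j]=1$.
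\end{itemize}
The graph is connected and has $O(q^2d^4)$ edges.

\paragraph{No case.}
Let $w,w'$ be vertices with heads $h,h'$. Let $y,y'$ be their second components, chosen arbitrarily for a vertex that carries a tag. If the heads are on the same side, put $\tau=\bot$. Otherwise put $\tau=(i,j)$, where $a_{hh'}$ shares a 1 with $b_y$ at $i$ and with $b_{y'}$ at $j$. Consecutive vertices of $w,[h,\tau],[h',\tau],w'$ are equal or adjacent, so the diameter is at most 3.

\paragraph{Yes case.}
Let $a_{hh'}$ be orthogonal to $b_y$, and suppose that a path of length at most 4 joins $(h,y)$ to $(h',y)$. Its first and last edges are not cross edges, so it has one or two cross edges.

If it has two, they are consecutive and have the same tag. Then both keep the side or both switch it, and the path ends on the wrong side.

If it has one, that edge joins $[h,(i,j)]$ to $[h',(i,j)]$, so $a_{hh'}[i]=a_{hh'}[j]=1$. It is the second or the second-to-last edge, so $b_y[i]=1$ or $b_y[j]=1$. This contradicts orthogonality. Hence the diameter is at least 5.

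A $(5/3-\eps)$-approximation in time $O(m^{3/2-\delta})$, amplified by repetition, would thus handle all $q$ groups in time $\tilde O(q\cdot q^{3-2\delta})\poly(d)=\tilde O(N^{2-\delta})\poly(d)$. This proves the case $k=3$.

\subsection{Four versus seven}

Now assign one list to each side $s$, and write its vectors as $V_s(h,t)$ with a \emph{head} $h\in[q]$ and a \emph{tail} $t\in[q]$. A \emph{short tag} is a pair $(c,c')\in[d]^2$, and a \emph{long tag} is a triple $(c_L,c_0,c_R)\in[d]^3$.

\paragraph{Construction of the graph.}
For each side $s$ and all $h,h',y,z\in[q]$ we create the vertices
\[
U_s(h,y,z),\quad T_s(h,y;\tau),\quad P_s(h,y;\tau),\quad Q_s(y;\tau),\quad \Pi_s(h,h'),\quad X_s(h),\quad O_s .
\]
The tag is arbitrary in $T_s$, and short in $P_s$ and $Q_s$. There are also vertices $Y(h_L,h_R;\tau)$, with a head for each side and a long tag. In $U_s(h,y,z)$, think of $z$ as a tail for side $s$ and of $y$ as a tail for side $\bar s$. The edges are as follows.
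\begin{enumerate}
\item $U_s(h,y,z)-T_s(h,y;\tau)$, if $V_s(h,z)$ is 1 at $c$ and $c'$ (for $\tau$ short) or at $c_s$ (for $\tau$ long).
\item $T_s(h,y;\tau)-T_s(h,y;\tau')$, for all $\tau\neq\tau'$.
\item $T_s(h_s,y;\tau)-Y(h_L,h_R;\tau)$, if $\tau$ is long and $V_{\bar s}(h_{\bar s},y)$ is 1 at $c_s$ and $c_0$.
\item $T_s(h,y;\tau)$ with $\tau$ short is joined to $\Pi_s(h,h')$ and $\Pi_s(h',h)$, for all $h'$.
\item $T_s(h,y;\tau)-P_s(h,y;\tau)-Q_s(y;\tau)$, for $\tau$ short.
\item $Q_s(y;(c,c'))-\Pi_{\bar s}(h,h')$, if $V_{\bar s}(h,y)[c]=V_{\bar s}(h',y)[c']=1$.
\item $X_s(h)$ is joined to every $P_s$-vertex with head $h$ and every $Y$-vertex with $h_s=h$.
\item $O_s$ is joined to $O_{\bar s}$, to all $\Pi_s$- and $P_s$-vertices, and to all $X$- and $Q$-vertices of both sides.
\end{enumerate}
Each edge involves at most three elements of $[q]$, so there are $O(q^3d^6)$ edges. The graph is connected.

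\paragraph{No case.}
All vertices other than the $U$- and $T$-vertices are within distance 2 of $O_L$, and hence within 4 of one another. Next, fix $u=U_s(h,y,z)$. We show that $u$ is within 4 of every vertex that is not a $T$-vertex.
\begin{itemize}
\item Through a $T$-vertex with a short tag, $u$ reaches $\Pi_s(h,h')$ and $\Pi_s(h',h)$ in two steps, for any $h'$. So it is within 4 of every $U_s$-vertex. It is also within 3 of $O_s$, and so within 4 of all vertices listed in item 8.
\item Given $h'$, choose $c_s=c_0$ to be a common 1 of $V_s(h,z)$ and $V_{\bar s}(h',y)$. Edges of types 1, 3 and 7 lead from $u$ to $X_{\bar s}(h')$ in three steps. So $u$ is within 4 of all $Y$- and $P_{\bar s}$-vertices.
\item Given $\Pi_{\bar s}(h',h'')$, let $V_s(h,z)$ share a 1 with $V_{\bar s}(h',y)$ at $c$ and with $V_{\bar s}(h'',y)$ at $c'$. Edges of types 1, 5, 5 and 6 with the tag $(c,c')$ lead there from $u$.
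\item Given $U_{\bar s}(h',y',z')$, consider the sequence $V_s(h,z)$, $V_{\bar s}(h',y)$, $V_s(h,y')$, $V_{\bar s}(h',z')$. Let $c_s,c_0,c_{\bar s}$ be common 1s of its three consecutive pairs. Edges of types 1, 3, 3 and 1 with this long tag lead there from $u$.
\end{itemize}
Finally, let $w=T_s(h,y;\tau)$ and $u=U_s(h,y,1)$. Every neighbor of $u$ is equal or adjacent to $w$. Hence $\dist(w,w')\le\max(2,\dist(u,w'))$ for every $w'$. Applying this at one or both ends covers the remaining pairs, so the diameter is at most 4.

\paragraph{Yes case.}
Let $v_s=V_s(h_s^*,t_s^*)$ for $s\in\{L,R\}$ be orthogonal, and put $u_s=U_s(h^*_s,t^*_{\bar s},t^*_s)$. On side $s$, call $(h,y)$ \emph{correct} if it equals $(h^*_s,t^*_{\bar s})$. Call a tag \emph{good} if $v_s$ is 1 at $c$ and $c'$ (short tag) or at $c_s$ (long tag).

We define two functions $\psi_L=-\psi_R$ on the vertices. On a vertex of side $s$, the value of $\psi_s$ is given by the following table.
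\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l}
$U_s(h,y,z)$ & $7/2$ at $u_s$; otherwise $3/2$ if $(h,y)$ is correct; otherwise $1/2$\\
$T_s(h,y;\tau)$, $(h,y)$ correct & $5/2$ if $\tau$ is good; otherwise $3/2$\\
$T_s(h,y;\tau)$, $(h,y)$ not correct & $-1/2$ if $\tau$ is long and $h\ne h_s^*$; otherwise $1/2$\\
$P_s(h,y;\tau)$ & $3/2$ if $(h,y)$ is correct and $\tau$ is good; otherwise $1/2$\\
$Q_s(y;\tau)$ & $1/2$ if $y=t^*_{\bar s}$ and $\tau$ is good; otherwise $-1/2$\\
$\Pi_s(h,h')$ & $3/2$ if $h^*_s\in\{h,h'\}$; otherwise $1/2$\\
$X_s(h)$ & $1/2$ if $h=h^*_s$; otherwise $-1/2$\\
$O_s$ & $1/2$
\end{tabular}
\end{center}
On $Y(h_L,h_R;\tau)$, set $\psi_s=3/2$ if $h_s=h_s^*$ and $h_{\bar s}\ne h^*_{\bar s}$. If both heads or neither head is the starred one, set $\psi_L=1/2$ when $v_R[c_0]=1$, and $\psi_R=1/2$ otherwise. In particular,
\begin{equation}
\label{eq:Y}
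\psi_s(Y)\in\{\tfrac32,\pm\tfrac12\}\text{ if }h_s=h_s^*,\qquad
\psi_s(Y)\in\{-\tfrac32,\pm\tfrac12\}\text{ if }h_s\ne h_s^*.
\end{equation}

We check that $\psi_s$ changes by at most 1 along each edge. For types 1, 2, 4, 5 and 8 this can be read from the table, since $u_s$ is adjacent only to $T$-vertices with good tags. Type 7 follows from the table and \eqref{eq:Y}. So does type 3 when $(h_s,y)$ is not correct. Two cases remain.

\emph{Type 3 with $(h_s,y)$ correct.} If $h_{\bar s}\ne h^*_{\bar s}$, then $\psi_s(Y)=3/2$, as required. Otherwise the edge condition says that $v_{\bar s}$ is 1 at $c_s$ and $c_0$, so $v_s$ is 0 at both. The tag is then not good, so the $T$-vertex has value $3/2$, and $\psi_s(Y)=1/2$.

\emph{Type 6.} Here $\psi_s(\Pi_{\bar s}(h,h'))\in\{-3/2,-1/2\}$, so we need only consider a $Q$-vertex of value $1/2$. For such a vertex, $y=t^*_{\bar s}$ and $v_{\bar s}$ is 0 at $c$ and $c'$. The edge condition then forces $h^*_{\bar s}\notin\{h,h'\}$, so the $\Pi$-vertex has value $-1/2$.

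Thus $\dist(u_L,u_R)\ge 7/2+7/2=7$. A $(7/4-\eps)$-approximation in time $O(m^{4/3-\delta})$ would therefore solve OV in time $q^{4-3\delta}\poly(d)=O(N^{2-3\delta/2})\poly(d)$. This completes the proof of Theorem~\ref{thm:main}(a).

\section{Overview of the general $k$ reduction}
\label{sec:overview}

This section is informal, and the proofs do not depend on it.

\subsection{The basic setup}
We cut the indices of two vectors into $K=2k$ labels and interleave them. The odd positions name a vector of the first list, and the even positions name a vector of the second. Anyone who knows all labels but one can therefore look up one of the two vectors in full. Moreover, omitting position $j$ and omitting position $j+1$ reveal different vectors.

A vertex is a collection of left and right stacks. In the Yes case, let $\alpha$ and $\beta$ be the largest values of $\agr$ among its left stacks and its right stacks. The potential $\beta-\alpha$ can be as small as $-(K-1)$ and as large as $K-1$. We want any two vertices to be $K-1$ steps apart in the No case, while in the Yes case a step changes the potential by at most 1.

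\subsection{The Diameter instance construction}
A step that changes stacks of only one side is harmless, however many stacks it changes. The dangerous step shortens a left stack and lengthens a right stack at once, since that could change the potential by 2.

We allow this step only when the left stack loses position $j$ and the right stack gains position $j+1$. Together they then name a pair of vectors. The step passes through an intermediate vertex that holds neither of these two labels, but holds a coordinate $c$. The edge entering it can check that one vector of the pair is 1 at $c$, and the edge leaving it can check the other. So the step is available exactly when the pair is not orthogonal, and no edge ever knows all $K$ labels.

\subsection{Why unequal labels?}
A vertex halfway between two left stacks has to remember a prefix of each. Either prefix might belong to the solution, so both must be kept until they have been checked against a growing right stack. A vertex may thus hold many short stacks beside one long stack. With labels of equal size, there would be more such vertices than pairs of vectors.

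We therefore let label sizes grow quickly from both ends toward the middle. The one label that a long stack is missing then outweighs all the short stacks beside it. This keeps the graph truly subquadratic in $N$, and it is the source of the exponent $17^{-k}$.

\section{The main theorem for general $k$}
\label{sec:general}

Fix $k\ge2$ and $K=2k$, and take an OV instance with lists of length $N$.

\subsection{Configurations}

\paragraph{Weights.}
We define positive integers $w_1,\dots,w_K$, with prefix sums $E(h)=w_1+\dots+w_h$, by
\[
w_1=1,\qquad w_{j+1}=\lceil 2K/j\rceil\, E(j)\quad(1\le j<k),\qquad w_{K+1-i}=w_i\quad(1\le i\le k).
\]
Let $W=E(K)$. By symmetry, $E(h)+E(K-h)=W$. For $1\le j<k$ we have $E(j+1)/E(j)\le 2+4k/j\le 6k/j$, and so
\begin{equation}
\label{eq:W}
W=2E(k)\le\frac{2(6k)^{k-1}}{(k-1)!}=\frac{(6k)^k}{3\cdot k!}\le\frac{(6e)^k}{3}<17^k .
\end{equation}

Let $q=\lceil N^{2/W}\rceil$, so that $q^W=O_k(N^2)$. The labels of position $i$ are the elements of $[q^{w_i}]$. The map $i\mapsto K+1-i$ preserves weights and swaps parities, so the odd positions and the even positions each have total weight $W/2$. Pad both lists to length $q^{W/2}$. Index the first list by the labels at the odd positions and the second list by the labels at the even positions.

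For an assignment $x$ of labels, let $V_j(x)$ be the vector indexed by the positions with the same parity as $j$. Thus $V_j(x)$ and $V_{j+1}(x)$ are the two vectors that $x$ names. The first does not depend on position $j+1$, and the second does not depend on position $j$.

\paragraph{Collections of stacks.}
Empty stacks are always discarded from multisets. For a multiset $\cS$ of stacks, $\len(\cS)$ is the largest length (0 if $\cS$ is empty), and $\tot(\cS)$ is the sum of the lengths. We obtain $\pop^r(\cS)$ by removing the top $r$ labels of each stack, or all its labels if it has fewer. We obtain $\cS|_h$ by cutting each stack longer than $h$ down to length $h$.

\begin{definition}[Configuration]
A \emph{configuration} is a pair $(\cL,\cR)$, consisting of a multiset of left stacks and a multiset of right stacks, such that
\[
\tot(\cL)\le K-1,\qquad \tot(\cR)\le K-1,\qquad \len(\cL)+\len(\cR)\le K-1 .
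\]
\end{definition}

Shortening stacks preserves these conditions. We also regard a configuration as the single multiset $\cL\cup\cR$.

\begin{lemma}
\label{lem:count}
There are $O_k(q^{W-1})$ configurations.
\end{lemma}
\begin{proof}
There are $O_k(1)$ choices for the sides and lengths of the stacks, and a stack $S$ of given side and length can be filled in $q^{E(|S|)}$ ways. So it suffices to show that $\sum_S E(|S|)\le W-1$ in every nonempty configuration.

Choose a longest stack, let $h$ be its length, and put $j=\min(h,K-1-h)\le k-1$. Every other stack has length at most $j$. On the side of the chosen stack this follows from the bound on $\tot$, and on the opposite side from the bound on $\len$. Since $K-h\ge j+1$,
\[
E(h)=W-E(K-h)\le W-E(j+1).
\]
If $j=0$, there are no other stacks and we are done.

Otherwise, the other stacks have total length at most $2K$. As $w_1\le\dots\le w_k$, the ratio $E(i)/i$ is nondecreasing for $i\le k$. The other stacks therefore contribute at most $2K\,E(j)/j\le w_{j+1}\le E(j+1)-1$.
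\end{proof}

\subsection{Defining the Diameter graph $G$}

The graph $G$ is bipartite. One part consists of the configurations. The other consists of \emph{connectors}, which are of two kinds.

\begin{definition}[Switch]
A \emph{switch} is a pair $(s,C)$ of a side and a configuration. It is adjacent to a configuration $H$ if $C$ arises from $H$ by removing the top label from some (possibly none) of the stacks on side $s$.
\end{definition}

\begin{definition}[Gate]
A \emph{gate} consists of an index $j\in[K-1]$, a multiset $C$ of stacks, left stacks $S_1,\dots,S_p$ of length $j-1$, right stacks $T_1,\dots,T_{p'}$ of length $K-j-1$, and a matrix $c\in[d]^{p\times p'}$. Here $1\le p,p'\le K$, and the $S_i$ and $T_{i'}$ may have length 0. A gate has two kinds of neighbors.
\begin{itemize}
\item A \emph{left neighbor} is a configuration $C\cup\{S_i+y_i\}_{i}\cup\{T_{i'}\}_{i'}$, where the $y_i$ are labels of position $j$ such that $V_j(S_i+y_i,T_{i'})[c_{i,i'}]=1$ for all $i,i'$.
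\item A \emph{right neighbor} is a configuration $C\cup\{S_i\}_{i}\cup\{T_{i'}+z_{i'}\}_{i'}$, where the $z_{i'}$ are labels of position $j+1$ such that $V_{j+1}(S_i,T_{i'}+z_{i'})[c_{i,i'}]=1$ for all $i,i'$.
\end{itemize}
\end{definition}

Both lookups are well defined: the first pair of stacks omits only position $j+1$, and the second omits only position $j$. We keep only those connectors that have a neighbor. Switches link every configuration to the empty one, so $G$ is connected.

\paragraph{Runtime analysis.}
A connector adjacent to a configuration $H$ is determined by $O_k(1)$ choices of indices and of roles for the stacks of $H$, together with the matrix $c$ in the case of a gate. So $H$ has $O_k(d^{K^2})$ neighbors, and they can be listed directly. By Lemma~\ref{lem:count}, $G$ has at most
\[
M=O_k\big(q^{W-1}d^{K^2}\big)
\]
edges. It can be built in $\tilde O(M)$ time, sorting the connectors to merge duplicates.

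\subsection{No case}

We first describe how to replace all stacks of one side.

\begin{lemma}
\label{lem:exchange}
Let $(\cL,\cR)$ and $(\cL',\cR)$ be configurations, and let $t$ be an integer with
\[
\max(\len(\cL),\len(\cL'))\le t\le K-1-\len(\cR).
\]
Then they are at distance at most $2t$. The same holds with the sides interchanged.
\end{lemma}
\begin{proof}
If $t=0$ they are equal. Otherwise let $\cL_r=\pop^r(\cL)\cup\pop^{t-r}(\cL')$ for $0\le r\le t$, so that $\cL_0=\cL$ and $\cL_t=\cL'$. For $0\le h\le t$ we have $\max(h-r,0)\le(1-r/t)h$. Therefore
\[
\tot(\cL_r)\le(1-r/t)\tot(\cL)+(r/t)\tot(\cL')\le K-1 .
\]
Also $\len(\cL_r)\le t$, so $(\cL_r,\cR)$ is a configuration. Both $(\cL_r,\cR)$ and $(\cL_{r+1},\cR)$ are adjacent to the switch with side $L$ and configuration $(\pop^{r+1}(\cL)\cup\pop^{t-r}(\cL'),\,\cR)$.
\end{proof}

\begin{lemma}
\label{lem:no}
In the No case, any two configurations are at distance at most $2(K-1)$.
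\end{lemma}
\begin{proof}
Let them be $H=(\cL,\cR)$ and $H'=(\cL',\cR')$. Write $a,b,a',b'$ for $\len(\cL)$, $\len(\cR)$, $\len(\cL')$, $\len(\cR')$.

\textbf{Case 1: $a+b'\le K-1$ and $a'+b\le K-1$.} Then $\max(a,a')+\max(b,b')\le K-1$. Apply Lemma~\ref{lem:exchange} with $t=\max(a,a')$ to reach $(\cL',\cR)$. Then apply it on the right side with $t=\max(b,b')$ to reach $H'$.

\textbf{Case 2: $a+b'\ge K$.} Up to interchanging $H$ and $H'$, this is the only other case. For $K-1-b'\le j\le a$, define the configuration
\[
H_j=\big(\cL|_j,\ \cR'|_{K-1-j}\big).
\]
Since $b\le K-1-a$, Lemma~\ref{lem:exchange} gives $\dist(H,H_a)\le2(K-1-a)$. Since $a'\le K-1-b'$, it also gives $\dist(H_{K-1-b'},H')\le2(K-1-b')$.

For $K-b'\le j\le a$, we exhibit a gate adjacent to both $H_j$ and $H_{j-1}$. Let $S_i+y_i$ run over the length-$j$ prefixes of the stacks in $\cL$ of length at least $j$. Let $T_{i'}+z_{i'}$ run over the length-$(K-j)$ prefixes of the stacks in $\cR'$ of length at least $K-j$. Each of these lists has between 1 and $K-1$ entries. Let $C$ consist of the remaining stacks of $\cL$ and $\cR'$.

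For each $i,i'$, the stacks $S_i+y_i$ and $T_{i'}+z_{i'}$ together assign a label to every position. The two vectors they name are not orthogonal, so we can let $c_{i,i'}$ be a coordinate where both are 1. Then $H_j$ is a left neighbor of this gate and $H_{j-1}$ is a right neighbor.

There are $a+b'-K+1$ such values of $j$. In total,
\[
\tfrac12\dist(H,H')\le(K-1-a)+(a+b'-K+1)+(K-1-b')=K-1.\qedhere
\]
\end{proof}

\subsection{Yes case}

Let $x^*$ name an orthogonal pair. For a multiset $H$ of stacks, let $\alpha(H)$ be the maximum of $\agr$ over its left stacks and $\beta(H)$ the maximum over its right stacks, with an empty maximum equal to 0. Put $\varphi(H)=\beta(H)-\alpha(H)$.

\begin{claim}
\label{cl:lip}
If configurations $H$ and $H'$ have a common neighbor, then $|\varphi(H)-\varphi(H')|\le1$.
\end{claim}
\begin{proof}
Placing one label on a stack raises $\agr$ by 0 or 1. It raises it by 1 only if the resulting stack agrees entirely with $x^*$.

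So every neighbor of a switch $(L,C)$ has potential $\varphi(C)$ or $\varphi(C)-1$. Every neighbor of a switch $(R,C)$ has potential $\varphi(C)$ or $\varphi(C)+1$.

Now consider a gate, and let $\varphi_0$ be the potential of $C\cup\{S_i\}_i\cup\{T_{i'}\}_{i'}$. Left neighbors have potential $\varphi_0$ or $\varphi_0-1$, and right neighbors have potential $\varphi_0$ or $\varphi_0+1$. Suppose that both $\varphi_0-1$ and $\varphi_0+1$ occur. Then some $S_i+y_i$ in a left neighbor and some $T_{i'}+z_{i'}$ in a right neighbor agree entirely with $x^*$, and hence so do $S_i$ and $T_{i'}$. The edge to the left neighbor gives $V_j(x^*)[c_{i,i'}]=1$. The edge to the right neighbor gives $V_{j+1}(x^*)[c_{i,i'}]=1$. This contradicts orthogonality.
\end{proof}

Let $u$ consist of the single left stack $(x_1^*,\dots,x^*_{K-1})$, and let $v$ consist of the single right stack $(x^*_K,\dots,x^*_2)$. Then $\varphi(v)-\varphi(u)=2(K-1)$. Since $G$ is bipartite, Claim~\ref{cl:lip} gives $\dist(u,v)\ge4(K-1)=8k-4$.

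\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
The configurations form a vertex cover of $G$. By Lemma~\ref{lem:no}, in the No case they are at pairwise distance at most $4k-2$. So Lemma~\ref{lem:transfer} applies with $D_0=4k$ and $D_1=8k-4$, whose ratio is $2-1/k$.

Take $\theta=1/(W-1)$, which exceeds $17^{-k}$ by \eqref{eq:W}. An $O(m^{1+\theta-\delta})$-time approximation would solve OV in time
\[
O(M^{1+\theta-\delta/2})=q^{W-(W-1)\delta/2}\poly(d)=O\big(N^{2-\delta(W-1)/W}\big)\poly(d),
\]
contradicting the OV conjecture.
\end{proof}

\section{The full tradeoff for graphs of degree three}
\label{sec:robust}

We now prove Theorem~\ref{thm:robust}. Fix $k\ge2$ and an even integer $\ell\ge2$, and put $D=k\ell$. From a $k$-OV instance we build a graph whose diameter is at most $k\ell$ in the No case and at least $(2k-1)\ell$ in the Yes case. For large $\ell$, this leaves enough room for Lemma~\ref{lem:transfer}.

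The idea is to let a stack shrink slowly, losing one label every $\ell$ steps, while it keeps a log of the coordinate arrays it once satisfied. Positions and labels are as in Lemma~\ref{lem:array}.

\subsection{Configurations}

\begin{definition}[Timed stack]
A \emph{timed stack} $\sigma$ has a side, a \emph{level} $h\in[D]$, a stack of that side with $\lfloor(h-1)/\ell\rfloor$ labels, and a \emph{log}. The log is a set of \emph{records} $(c,h_0)$, where $c$ is a coordinate array and $h<h_0\le D$, with at most $D$ records for each value of $h_0$. The \emph{age} of a record is $h_0-h$.
\end{definition}

To \emph{lower} $\sigma$, first add to its log at most $D$ records $(c,h)$, each with an array $c$ that the stack of $\sigma$ satisfies. Then decrease the level by one, and remove the top label if the new level requires it. A timed stack that reaches level 0 disappears. For a multiset $P$ of timed stacks, $P^-$ denotes any result of lowering each member once.

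\begin{definition}[Timed configuration]
A left and a right timed stack are \emph{separated} if their logs contain records with the same array whose ages add up to at least $D$. A \emph{timed configuration} is a multiset of timed stacks whose levels add up to at most $D$, and in which every left member is separated from every right member.
\end{definition}

\subsection{Defining the Diameter graph}

The vertices are the timed configurations. Two distinct vertices are adjacent if they can be written as $P\cup Q^-$ and $P^-\cup Q$ for some multisets $P,Q$ of timed stacks. Lowering all members of a vertex gives a vertex. So every vertex is linked to the empty one, and the graph is connected.

\paragraph{Runtime analysis.}
Consider an edge, and assume by symmetry that $P$ is nonempty. The levels in $P\cup Q^-$ add up to at most $D$. Hence the number of labels in $P\cup Q$ is at most
\[
\frac1\ell\sum_{\sigma\in P\cup Q}\big(h(\sigma)-1\big)\le\frac{D-|P|}{\ell}<k .
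\]
Likewise, a vertex has at most $k-1$ labels. Apart from its labels, an edge is described by at most $2D$ sides, levels and logs, together with the added records. These allow $d^{O_{k,\ell}(1)}$ possibilities. So the graph has at most $M=O(N^{k-1})\poly(d)$ edges. It can be built in $\tilde O(M)$ time by enumerating and testing all such descriptions.

\subsection{No case}

Let $H,H'$ be vertices. For each $\sigma\in H$ and $\sigma'\in H'$ on opposite sides, Lemma~\ref{lem:array} gives an array $c_{\sigma\sigma'}$ that both of their stacks satisfy.

For a member $\sigma$ of $H$ or $H'$, let $\sigma^{(r)}$ be the result of lowering it $r$ times, as follows. The first lowering records all the arrays just chosen for $\sigma$, of which there are at most $D$. Later lowerings record nothing. For $0\le r\le D$, put
\[
H_r=\{\sigma^{(r)}:\sigma\in H\}\cup\{\sigma'^{(D-r)}:\sigma'\in H'\}.
\]
Then $H_0=H$ and $H_D=H'$. As in Lemma~\ref{lem:exchange}, the levels in $H_r$ add up to at most $(1-r/D)D+(r/D)D=D$.

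Consider two members of $H_r$ on opposite sides. If they come from the same endpoint, they are still separated, because records persist and their ages grow. If they come from different endpoints, they are separated by $c_{\sigma\sigma'}$, with ages $r$ and $D-r$. So each $H_r$ is a vertex.

Taking $P=\{\sigma^{(r)}:\sigma\in H\}$ and $Q=\{\sigma'^{(D-r-1)}:\sigma'\in H'\}$ shows that $H_r$ and $H_{r+1}$ are equal or adjacent. Thus the diameter is at most $D$.

\subsection{Yes case}

Fix a solution $x^*$. For an array $c$ and a side $s$, let $p_s(c)$ be the largest $p\le k-1$ such that the stack of side $s$ and length $p$ taken from $x^*$ satisfies $c$. By Lemma~\ref{lem:array},
\begin{equation}
\label{eq:pc}
p_L(c)+p_R(c)\le k-1 .
\end{equation}
Define the \emph{value} of a timed stack $\sigma$ with side $s$, level $h$ and stack $S$ by
\[
\eta(\sigma)=\min\Big\{\,h,\ \ \ell\,(\agr(S)+1),\ \ \min_{(c,h_0)\text{ in the log}}\big(\ell\,(p_s(c)+1)-(h_0-h)\big)\Big\}.
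\]

\begin{claim}
\label{cl:value}
Lowering a timed stack decreases its value by 0 or 1, unless it disappears, in which case its value was at most 1. The values of two separated timed stacks add up to at most $\ell$.
\end{claim}
\begin{proof}
A timed stack that disappears had level 1, so its value was at most 1.

Otherwise, consider first $\min\{h,\ell(\agr(S)+1)\}$. If $\agr(S)$ does not change, this quantity drops by 0 or 1. If $\agr(S)$ changes, then $S$ agreed entirely with $x^*$ and lost its top label. In that case $h-1=\ell\agr(S)$, and the quantity goes from $h$ to $h-1$.

The term of each old record drops by exactly 1. A new record has an array $c$ that $S$ satisfies, so $p_s(c)\ge\agr(S)$. After the lowering, its term is $\ell(p_s(c)+1)-1\ge\eta(\sigma)-1$. This proves the first statement.

For a separated pair, adding the terms of the two matching records and using \eqref{eq:pc} bounds the sum of the values by $\ell(k+1)-D=\ell$.
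\end{proof}

For a vertex $H$, let $\alpha(H)$ be the maximum of 0 and the values of its left members. Define $\beta(H)$ in the same way from its right members. By Claim~\ref{cl:value}, each of $\alpha$ and $\beta$ changes by at most 1 along an edge, and $\alpha+\beta\le\ell$ at every vertex where both are positive. Put
\[
\varphi(H)=\max\big(\beta(H)-\ell/2,\,0\big)-\max\big(\alpha(H)-\ell/2,\,0\big).
\]

Suppose that both terms of $\varphi$ change along some edge. Since all these quantities are integers, $\alpha$ and $\beta$ are then at least $\ell/2$ at both ends, and $\alpha\ge\ell/2+1$ at one end. At that end $\alpha+\beta>\ell$, which is impossible. So at most one term changes, and $\varphi$ changes by at most 1 along every edge.

Let $u$ consist of one left timed stack with level $D$, an empty log, and labels $x^*_1,\dots,x^*_{k-1}$. Let $v$ be its right counterpart, with labels $x^*_k,\dots,x^*_2$. Both timed stacks have value $D$, so
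\[
\dist(u,v)\ge\varphi(v)-\varphi(u)=2D-\ell=(2k-1)\ell .
\]

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Choose $\ell$ so large that $(2k-1)\ell/(k\ell+2)$ exceeds both 1 and $2-\frac1k-\eps$. Apply Lemma~\ref{lem:transfer} with all vertices as the cover, $D_0=k\ell+2$, $D_1=(2k-1)\ell$ and $\theta=1/(k-1)$. An $O(m^{1+\theta-\delta})$-time approximation would solve $k$-OV in time $O(N^{k-(k-1)\delta/2})\poly(d)$, contradicting the hypothesis.
\end{proof}

\begin{thebibliography}{CLRSTV14}

\bibitem[ACIM99]{ACIM99}
D.~Aingworth, C.~Chekuri, P.~Indyk, and R.~Motwani.
Fast estimation of diameter and shortest paths (without matrix multiplication).
\emph{SIAM J. Comput.}, 28(4):1167--1181, 1999.

\bibitem[Bon21]{Bon21}
\'E.~Bonnet.
4 vs 7 sparse undirected unweighted Diameter is SETH-hard at time $n^{4/3}$.
In \emph{ICALP}, 2021. arXiv:2101.02312.

\bibitem[BRSVW18]{BRSVW18}
A.~Backurs, L.~Roditty, G.~Segal, V.~Vassilevska Williams, and N.~Wein.
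Towards tight approximation bounds for graph diameter and eccentricities.
In \emph{STOC}, 2018. arXiv:1808.08494.

\bibitem[CGR16]{CGR16}
M.~Cairo, R.~Grossi, and R.~Rizzi.
New bounds for approximating extremal distances in undirected graphs.
In \emph{SODA}, 2016.

\bibitem[Chu26]{Chu26}
N.~Chukhin.
Exhaustive search is hard to beat in constant depth for Hyperclique and Orthogonal Vectors.
arXiv:2611.06231, 2026.

\bibitem[CLRSTV14]{CLRSTV14}
S.~Chechik, D.~H. Larkin, L.~Roditty, G.~Schoenebeck, R.~E. Tarjan, and V.~Vassilevska Williams.
Better approximation algorithms for the graph diameter.
In \emph{SODA}, 2014.

\bibitem[DE16]{DE16}
S.~Dahlgaard and J.~Evald.
Tight hardness results for distance and centrality problems in constant degree graphs.
arXiv:1609.08403, 2016.

\bibitem[DLV21]{DLV21}
M.~Dalirrooyfard, R.~Li, and V.~Vassilevska Williams.
Hardness of approximate diameter: Now for undirected graphs.
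In \emph{FOCS}, 2021. arXiv:2106.06026.

\bibitem[DW21]{DW21}
M.~Dalirrooyfard and N.~Wein.
Tight conditional lower bounds for approximating diameter in directed graphs.
In \emph{STOC}, 2021.

\bibitem[Fis26]{Fis26}
N.~Fischer.
The Hyperclique Hypothesis is false.
arXiv:2611.03880, 2026.

\bibitem[KRQV26]{KRQV26}
Y.~Kirkpatrick, L.~Roditty, R.~Qi, and V.~Vassilevska Williams.
New diameter approximations via distance oracle techniques.
arXiv:2604.27142, 2026.

\bibitem[Li21]{Li21}
R.~Li.
Settling SETH vs.\ approximate sparse directed unweighted diameter (up to (NU)NSETH).
In \emph{STOC}, 2021. arXiv:2008.05106.

\bibitem[OAI26]{OAI26}
OpenAI.
The Exponential Time Hypothesis is false.
Preprint, \url{https://github.com/openai/math}, October 2026.

\bibitem[RV13]{RV13}
L.~Roditty and V.~Vassilevska Williams.
Fast approximation algorithms for the diameter and radius of sparse graphs.
In \emph{STOC}, 2013.

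\bibitem[Wil05]{Wil05}
R.~Williams.
A new algorithm for optimal 2-constraint satisfaction and its implications.
\emph{Theor. Comput. Sci.}, 348(2--3):357--365, 2005.

\end{thebibliography}
\end{document}
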